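# Gaussian free field fluctuations and local limits of random Young tableaux of arbitrary skew shape

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study large uniform random Young tableaux of skew shape $\lambda/\mu$, with no regularity assumption on either boundary. We show that:

- the limiting density of beads is continuous, and the limiting height function is smooth wherever this density is positive (the liquid region);
- the height fluctuations of a Poissonized tableau converge to the Gaussian free field on the liquid region, with Dirichlet boundary conditions;
- at every liquid point, the local limit is the infinite bead process.

For standard tableaux, the local limit is the same and the fluctuations are those of a conditioned free field. The proofs use no explicit formula for the correlation kernel. They rest on a rigidity theorem for real polynomials whose derivatives form a Sturm sequence.

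## 1. Introduction

### 1.1. Overview

A uniform random Young tableau of a large shape is a random surface. One would like to know its limit, its fluctuations around that limit, and its local structure.

For straight shapes, limiting surfaces go back to Biane [Bia98] and Pittel–Romik [PR07]. Borga, Boutillier, Féray and Méliot [BBFM23] analysed the contour integral kernel of Gorin and Rahman [GR19] for dilations of a fixed diagram. They determined the liquid region and proved local convergence of Poissonized tableaux to Boutillier's bead process [Bou09]. Raposo [Rap25] used symmetric group characters to show that the fluctuations for straight shapes are given by a conditioned Gaussian free field.

For skew shapes with two macroscopic boundaries, these tools are not available. The known results concern the leading order: asymptotic enumeration [MPT18] and a variational principle for the limit shape [Sun18, Gor20]. To our knowledge, neither the fluctuations nor the local limits were known for general skew shapes. We determine both.

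- The limiting bead density is continuous, and the complex Burgers equation holds classically where it is positive (Theorem 2).
- The fluctuations converge to the Gaussian free field (Theorem 3). Test functions may cross the frozen boundary, about which nothing is assumed.
- The local limit is the bead process (Theorem 4).
- Both limit theorems pass to standard tableaux (Corollary 5).

The parallel questions for lozenge tilings have a long history. Local statistics in general domains were identified by Aggarwal [Agg23], and regularity of the limit shape is due to De Silva and Savin [DS10]. The free field, predicted by Kenyon and Okounkov [KO07], was obtained for several classes of polygons in [Pet15, BG18, Hua26], among other works. Tableaux are a degeneration of tilings of infinitely elongated domains, so these theorems do not apply to them, and we do not use them.

### 1.2. Skew tableaux, particles and bead configurations

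Let $\mu\subset\lambda$ be Young diagrams inside a rectangle $R$ of half-perimeter $N$, and put $n=|\lambda/\mu|$. In the Russian convention, the boundary of a diagram $\nu\subset R$ is a path with $N$ steps. We place a *particle* at site $i$ if step $i$ goes up. The set $I_\nu\subset\{1,\dots,N\}$ of particles has a cardinality $a$ depending only on $R$.

We write $h_I(x)=|I\cap[1,x]|$ and $h_\nu=h_{I_\nu}$. Vertical columns of boxes are called *threads*. Adding a box on thread $x$ moves a particle from $x+1$ to $x$, and raises $h_\nu(x)$ by one.

A *Poissonized tableau* is a map $T:\lambda/\mu\to[0,1]$ increasing along rows and columns. These maps form a polytope, of volume $\operatorname{vol}(\lambda/\mu)$, and we take $T$ uniformly in it. A box $\square$ on thread $x$ gives a *bead* at $(x,T(\square))$. We set
$$\nu(t)=\mu\cup\{T\le t\},\qquad h(x,t)=h_{\nu(t)}(x).$$
Thus $h(x,t)-h(x,0)$ counts the beads on thread $x$ up to height $t$.

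Throughout, $\lambda$ and $\mu$ depend on $N\to\infty$. Our only assumption is that the mean height converges:
$$H_N(x,t):=N^{-1}\,\mathbb E\,h(Nx,t)\longrightarrow H(x,t),\qquad (x,t)\in\mathbb R\times[0,1].\tag{1}$$
By Lemma 7 below, every sequence of shapes has a subsequence satisfying (1), and the convergence is then uniform. For discretizations of a fixed skew shape, (1) is given by [Sun18, Theorem 7.15].

### 1.3. The limiting height function and the liquid region

**Definition 1.** The *liquid region* $L$ is the set of points of $\mathbb R\times(0,1)$ at which $H$ is differentiable and $H_t>0$. The *bead density* $j$ equals $H_t$ on $L$ and $0$ elsewhere.

Here and below, subscripts on functions of two real variables denote partial derivatives. Lemma 7 shows that, wherever $H$ is differentiable,
$$0\le H_t\le \frac{\min(H_x,1-H_x)}{2\sqrt{t(1-t)}}.\tag{2}$$
So at each point of $L$ there is a unique $w$ in the upper half-plane $\mathbb H$ such that
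$$\arg w=\pi H_x,\qquad \Im w=\pi H_t.\tag{3}$$

**Theorem 2.** *The density $j$ is continuous on $\mathbb R\times(0,1)$. On the open set $L$, the function $H$ is smooth and*
$$w_t=w\,w_x.\tag{4}$$

### 1.4. Fluctuation results

On $L$ consider the elliptic operator
$$\mathcal Lu=\partial_t\Big(\frac{u_t-\Re w\,u_x}{j}\Big)+\partial_x\Big(\frac{|w|^2u_x-\Re w\,u_t}{j}\Big).\tag{5}$$
For $\varphi$ smooth on $[0,1]^2$, let $G\varphi$ be the solution of $\mathcal Lu=-\varphi$ that is continuous on $\overline L$ and vanishes on $\partial L$. Its existence is shown in Section 7.

The centered Gaussian field with covariance $G$ is the Dirichlet Gaussian free field on $L$, for the complex structure whose holomorphic functions solve $z_t=wz_x$. In a holomorphic coordinate, its covariance has the singularity $-\frac1{2\pi^2}\log|z-z'|$.

**Theorem 3** (Gaussian free field). *For every smooth $\varphi$ on $[0,1]^2$, the random variable*
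$$\iint\varphi(x,t)\big(h(Nx,t)-\mathbb Eh(Nx,t)\big)\,dx\,dt$$
*converges, in distribution and in moments, to a centered Gaussian variable of variance $\iint_L\varphi\,G\varphi$.*

Joint convergence for several test functions follows by linearity.

### 1.5. Local limit results

For $w\in\mathbb H$, let $M_w$ be the determinantal process on $\mathbb Z\times\mathbb R$ with kernel
$$\big((x,t),(y,s)\big)\longmapsto\frac1{2\pi i}\int_{\bar w}^{w}\zeta^{x-y}e^{(t-s)\zeta}\,d\zeta.\tag{6}$$
The path passes to the right of $0$ if $t\le s$, and to the left otherwise. After transposing the kernel and changing $\zeta$ to $-\zeta$, [BBFM23, Section 4.3] identifies $M_w$ as the bead process of intensity $\Im w$ and skewness $-\Re w/|w|$.

**Theorem 4** (Bulk universality). *Let $x_N\in\mathbb Z$ and $(x_N/N,t_N)\to p\in L$. Then the point process*
$$\{(x-x_N,\,N(t-t_N)):(x,t)\text{ is a bead}\}$$
*converges in distribution to $M_{w(p)}$.*

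**Corollary 5** (Standard tableaux). *Suppose $m=\lim n/N^2$ is positive, and replace $T$ by $\mathsf T/n$, where $\mathsf T$ is a uniform standard tableau of shape $\lambda/\mu$. Then Theorem 4 still holds. The convergence in distribution of Theorem 3 holds with variance*
$$\iint_L\varphi\,G\varphi-\frac1m\int_0^1\!\!\int_0^1\bar\varphi(t)\bar\varphi(s)\big(\min(t,s)-ts\big)\,dt\,ds,\qquad \bar\varphi(t)=\int\varphi j\,dx.$$

This is the variance of the free field conditioned to have zero integral on every horizontal line.

### 1.6. Methods

Adding a box to $\mu$ changes the correlation kernel by a rank-one term $\psi\gamma$. Total positivity shows that the coordinates of each factor form a Sturm sequence of successive derivatives, whose zeros are distributed macroscopically like the beads. Our main analytic result says that such a sequence is locally a plane wave. It follows that the response of the mean height to one extra box is asymptotically $\mathcal L$-harmonic. These responses are the jumps of a martingale, whose bracket we compute with Hadamard's variational formula.

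Several ideas are borrowed. The amplitude map of Section 4 is a semi-discrete relative of T-graphs and t-embeddings [KS04, CLR23]. Plane waves arising from repeated differentiation appear, under global hypotheses, in [FR05]. The iteration is De Giorgi's improvement of flatness (see [Sav07]), and the blow-up in Section 5 is modelled on [AC81]. The link between Hadamard's formula and the free field is developed in [HN14].

### 1.7. Future work

1. We say nothing about the microscopic behaviour at $\partial L$. Airy statistics are expected at its regular points.
2. It would be interesting to make Theorems 3 and 4 quantitative, and to find the law of a single entry at scale $\sqrt{\log N}/N$.

### 1.8. Outline of the paper

Section 2 collects exact identities and a priori bounds. Section 3 locates the zeros of $\psi$, and Section 4 contains the deterministic analysis. Theorems 2, 4 and 3 are proved in Sections 5, 6 and 7, and Corollary 5 in Section 8. For standard elliptic theory we refer to [GT01].

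## 2. Preliminaries

### 2.1. Monotonicity and concentration

Call $y$ a *corner* if a box of $\lambda$ can be added to $\mu$ on thread $y$, and let $\mu^y$ be the resulting diagram. With $\mathbb E^y$ the expectation for $\lambda/\mu^y$, put
$$r_y=\frac{\operatorname{vol}(\lambda/\mu^y)}{\operatorname{vol}(\lambda/\mu)},\qquad \Psi^y=\mathbb E^yh-\mathbb Eh.$$

**Lemma 6.** *The number $r_y$ is non-decreasing in $\lambda$, and*
$$\Psi^y\ge0,\qquad\sum_x\Psi^y(x,t)=1-t,\qquad\sum_yr_y=n.\tag{7}$$

*Proof.* The polytope of tableaux is stable under pointwise minimum and maximum, so the FKG inequality holds [KR80]. Let $\square=\mu^y/\mu$. Conditioning on the decreasing event $\{T(\square)\le\varepsilon\}$ and letting $\varepsilon\to0$ gives $\Psi^y\ge0$.

Enlarging $\lambda$ multiplies the law of the old entries by a decreasing function. It therefore increases $r_y$, which is the density of $T(\square)$ at $0$. The two sums follow because the unordered entries are independent and uniform. ∎

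**Lemma 7.** *Let $\rho=\frac12\mathbb E|I_{\nu(t)}\cap\{x,x+1\}|$. Then*
$$\partial_t\mathbb Eh(x,t)\le\frac{N\min(\rho,1-\rho)}{2\sqrt{t(1-t)}}.\tag{8}$$
*Consequently (2) holds.*

*Proof.* The left side is a sum over pairs $\nu\subset\nu'$ differing by one box on thread $x$. The square of the corresponding term is
$$\frac{\mathbb P(\nu(t)=\nu)\,\mathbb P(\nu(t)=\nu')}{t(1-t)}\cdot\frac{\operatorname{vol}(\nu/\mu)}{\operatorname{vol}(\nu'/\mu)}\cdot\frac{\operatorname{vol}(\lambda/\nu')}{\operatorname{vol}(\lambda/\nu)}.$$
By Lemma 6 and its image under a half-turn, the last two ratios increase when $(\mu,\lambda)$ is replaced by $(\varnothing,R)$. With $\Delta$ the Vandermonde product, Frobenius' formula reads
$$\operatorname{vol}(\nu)=\frac{\Delta(I_\nu)}{\prod_{i\in I_\nu}(N-i)!},\qquad\operatorname{vol}(R/\nu)=\frac{\Delta(I_\nu)}{\prod_{i\in I_\nu}(i-1)!}.$$
So the product of the two ratios is at most $x(N-x)\le N^2/4$.

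Now bound each geometric mean of probabilities by the arithmetic mean. These means add up to half the probability that exactly one of $x,x+1$ is occupied, hence to at most $\min(\rho,1-\rho)$. This proves (8).

In the limit, (2) holds almost everywhere. At a point of differentiability, the gradient is the limit of its averages over small squares, so (2) holds there too. ∎

Let $\mathcal F_s$ be the history of $\nu(\cdot)$ up to time $s$. Given $\mathcal F_s$, the remaining entries form a uniform tableau of shape $\lambda/\nu(s)$ with values in $[s,1]$. Let $r_y(s)$ and $\Psi^y_s$ be the jump rates and responses of this conditional model.

For bounded $\varphi$, the martingale
$$\mathsf M_s=\mathbb E\Big[\iint\varphi(x,t)h(Nx,t)\,dx\,dt\,\Big|\,\mathcal F_s\Big]$$
has finite variation. Its possible jumps and its predictable bracket are
$$D_y(s)=\int_s^1\!\!\int\varphi(x,t)\Psi^y_s(Nx,t)\,dx\,dt,\qquad d\langle\mathsf M\rangle_s=\sum_yr_y(s)D_y(s)^2\,ds.\tag{9}$$
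By (7), $|D_y(s)|\le\|\varphi\|_\infty(1-s)/N$ and $\sum_yr_y(s)\le N^2/(1-s)$. Hence the bracket has density at most $\|\varphi\|_\infty^2$. Bernstein's inequality for martingales [SW86, Appendix B] gives, for $\|\varphi\|_\infty\le1$,
$$\mathbb P(|\mathsf M_1-\mathsf M_0|>u)\le2\exp\Big(-\frac{u^2}{2+2u/N}\Big).$$

Take for $\varphi$ the indicators of small squares and use the monotonicity of $h$. For $\varepsilon>0$ and $t\in(0,1)$, we obtain $c>0$ such that, for large $N$ and all $x$,
$$\mathbb P\big(|h(x,t)-\mathbb Eh(x,t)|>\varepsilon N\big)\le e^{-cN^2}.\tag{10}$$

### 2.2. The correlation kernel and its rank-one variations

Put $A=I_\mu$ and $B=I_\lambda$. On $\mathbb R^N$ let $(Sg)_x=g_{x+1}$, with $g_{N+1}=0$, and $(Xg)_x=xg_x$. Then $[S,X]=S$. The matrix $e^{tS}$ is totally nonnegative for $t\ge0$, since by Aitken's formula
$$\det(e^{tS})_{I_\nu,I_\mu}=t^{|\nu/\mu|}\operatorname{vol}(\nu/\mu),$$
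with value $0$ unless $\mu\subset\nu$. In particular the spaces
$$V_t=e^{tS}\mathbb R^A,\qquad W_t=e^{(t-1)S}\mathbb R^{B^c}$$
are complementary. Let $K_t=e^{tS}K_0e^{-tS}$ be the projection onto $V_t$ along $W_t$.

The usual Eynard–Mehta computation shows that $K_t(x,x)$ is the probability that $x$ is occupied at time $t$. It also shows that the beads are determinantal, with kernel
$$\big((x,t),(y,s)\big)\longmapsto\big[e^{(t-s)S}(K_s-\mathbf 1_{t>s})\big](x+1,y).\tag{11}$$
Indeed, insert the matrices $1+\varepsilon_iE_{x_i,x_i+1}$ at times $t_i$ in the product $e^S$. By Cauchy–Binet, the coefficient of $\prod\varepsilon_i$ in the normalized $(B,A)$ minor is the correlation function. The matrix determinant lemma then gives (11). Inserting $1+\varepsilon E_{x,x}$ gives the first assertion.

For a polynomial $p$ we have $\operatorname{tr}(p(X)K_t)=\operatorname{tr}(p(X-tS)K_0)$. This proves the following.

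**Lemma 8.** *The sum $\sum_xx^k\Psi^y(x,t)$ is a polynomial in $t$ of degree at most $k+1$.*

Call the shape *connected* if it meets every thread. Any shape splits along its empty threads into independent connected pieces, each living on an interval of sites. From now on, $K$ and the vectors below refer to one piece, whose sites we label $1,\dots,M$, with $M\le N$.

For a corner $y$, that is, for $y\notin A$ and $y+1\in A$, define a column and a row vector by
$$\psi^y(t)=e^{tS}(1-K_0)\delta_y,\qquad\gamma^y(t)=\delta_{y+1}^{\mathsf T}K_0e^{-tS}.$$
Up to a scalar, $\psi=\psi^y$ is characterized by three conditions: $\psi_x'=\psi_{x+1}$, the vector $\psi(0)$ is supported on $A\cup\{y\}$, and $\psi(1)$ vanishes on $B$. Reversing the sites and exchanging particles and holes shows that $\big((-1)^x\gamma^y_{M+1-x}\big)_x$ is such a vector for the conjugate shape.

Let $K^y$ be the projection for $\lambda/\mu^y$, and put $U=(1-K)SK$ and $\widetilde U=KS(1-K)$.

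**Lemma 9.** *We have*
$$r_y(K^y-K)=\psi^y\gamma^y,\qquad U=\sum_y\psi^y\gamma^y,\tag{12}$$
$$\partial_tK=[S,K]=U-\widetilde U,\qquad[X,K]=-tU-(1-t)\widetilde U.\tag{13}$$
*For every shape, connected or not,*
$$\sum_yr_y\Psi^y(x,t)=(1-t)\,\partial_t\mathbb Eh(x,t).\tag{14}$$

*Proof.* It suffices to check (12) at $t=0$, where $r_y=K_0(y+1,y)$. The matrix $K_0+\psi^y\gamma^y/r_y$ kills $W_0$ and fixes $\delta_i$ for $i\in I_{\mu^y}$, so it equals $K^y_0$. The formula for $U$ follows from $S=\sum\delta_y\delta_{y+1}^{\mathsf T}$.

The space $V_t$ is invariant under $X+tS$, and $W_t$ under $X-(1-t)S$. Hence $(1-K)XK=-tU$ and $KX(1-K)=(1-t)\widetilde U$, which gives (13).

Finally, (13) gives $U=(1-t)\partial_tK-[X,K]$. Summing diagonal entries up to $x$ yields (14) on each piece. ∎

## 3. Locating the zeros of the rank-one factors

**Definition 10.** A *wave* on a rectangle of $\mathbb R^2$ is a family of real polynomials $g_x$ such that $g_x'=g_{x+1}$ and, at points $(x,t)$ of the rectangle,
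$$g_x(t)=0\ \Longrightarrow\ g_{x-1}(t)\,g_{x+1}(t)<0.$$
Its *height* $h_g$ is defined up to a constant. It increases by one from $x$ to $x+1$ when $g_xg_{x+1}<0$, and by one along thread $x$ at each zero of $g_x$. It does not change otherwise.

**Lemma 11.** *Each $\psi=\psi^y$ is a wave on $[1,M]\times(0,1)$. Its height $h_\psi(x,t)$ is the number of sign changes of $(\psi_1(t),\dots,\psi_x(t))$.*

*Proof.* By Cramer's rule, the constant $\psi_M$ is a nonzero multiple of the $(B,A\cup\{y\}\setminus\{M\})$ minor of $e^S$. This minor is positive by connectedness, so no $\psi_x$ vanishes identically.

Totally nonnegative matrices do not increase the number of sign changes [Kar68]. Starting from time $0$, we see that $\psi(t)$ has at most $a$ sign changes. Starting from time $1$, we see that $((-1)^x\psi_x(t))_x$ has at most $M-a-1$. So $\psi(t)$ has exactly $a$ sign changes whenever no entry vanishes.

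By Taylor's formula, a maximal block of $k$ vanishing entries destroys $k$ sign changes as $t$ increases, and creates at most one, with its left neighbour. Thus $k=1$ and the two neighbours have opposite signs. ∎

**Proposition 12.** *We have $h_{\psi^y}(x,t)=\mathbb Eh(x,t)+o(N)$, uniformly in $x$ and $y$, and locally uniformly in $t\in(0,1)$.*

*Proof.* By monotonicity, we may fix $t$ outside the countable set where an entry of some $\psi^y$ vanishes. Fix $x$ and put
$$Y=(e^{tS})_{\bullet,A\cup\{y\}},\qquad Z=(e^{(1-t)S})_{B,\bullet}.$$
Write $Y_J$ and $Z_I$ for their maximal minors, and define
$$v_i(z)=\sum_{I\not\ni i}(-1)^{h_I(i)}\,Y_{I\cup\{i\}}Z_I\,z^{h_I(x)},\qquad P(z)=v_x(-z),\tag{15}$$
where $|I|=a$. The coefficients of $P$ are nonnegative.

Let $\Pi_z$ multiply the first $x$ coordinates by $z$. By Cauchy–Binet, $v_i(z)$ is the determinant of the $i$-th row of $Y$ stacked on $Z\Pi_zY$. So $v(z)\in\operatorname{Im}Y$ and $Z\Pi_zv(z)=0$. In particular $v(1)$ is a nonzero multiple of $\psi(t)$.

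*Step 1: $P(z)=c\prod_k(z+z_k)$ with $z_k\ge0$, and $h_\psi(x,t)=\#\{k:z_k<1\}$.*

No entry of $v(1)$ vanishes, so by approximation we may assume that all $Y_J$ and $Z_I$ are positive. We use the Gantmacher–Krein theorem [Kar68, Chapter 5]: a nonzero vector of $\operatorname{Im}Y$ has at most $a$ sign changes, and a nonzero vector of $\ker Z$ has at least $a$, whatever signs are given to zero entries.

Hence, for $z>0$, the vector $v(z)$ has exactly $a$ sign changes, and each zero entry lies between entries of opposite signs. The number $l(z)$ of sign changes of $(v_1,\dots,v_x)$ therefore changes only at zeros of $P(-z)$, and by at most one.

Let $d_0=\max(0,a-M+x)$ and $d_1=\min(a,x-1)$ be the lowest and highest degrees in $P$. The dominant terms of (15) show the following.

- As $z\to\infty$, the entries $v_1,\dots,v_x$ alternate if $x-1\le a$. Otherwise $v_x,\dots,v_M$ have one sign. So $l=d_1$.
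- As $z\to0$, the entries $v_1,\dots,v_x$ are positive if $M-x\ge a$. Otherwise $v_x,\dots,v_M$ alternate. So $l=d_0$.

Thus $P(-z)$ has $d_1-d_0$ positive roots, and $l$ increases at each of them. This proves the claim.

*Step 2: for fixed $z>0$, $P(z)/P(1)\le z^{\mathbb Eh(x,t)}e^{o(N)}$.*

Adding an element to a poset with fewer than $N^2$ elements multiplies its number of linear extensions by a factor in $[1,N^2]$. So skew shapes differing by $O(N)$ boxes have the same volume up to a factor $e^{O(N\log N)}$. By Aitken's formula, a nonzero weight $Y_{I\cup\{x\}}Z_I$ agrees up to such a factor with
$$\operatorname{vol}(\lambda/\mu)\,\mathbb P(\nu(t)=\nu),$$
provided $\mu\subset\nu\subset\lambda$ and $|h_I-h_\nu|\le4$.

Every $I$ of nonzero weight has such a $\nu$, given by $h_\nu=\max(h_I,h_\mu)$. Conversely, given $\nu$, choose any $I_0$ of nonzero weight and put $J=I_\nu\setminus\{x\}$. The pointwise median of $h_J-3$, $h_{I_0}$ and $h_J+3$ is the height of a suitable $I$.

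There are at most $2^N$ sets $I$. So by (10), the law with generating function $P(z)/P(1)$ gives mass $e^{-cN^2+O(N\log N)}$ to values at distance more than $\varepsilon N$ from $\mathbb Eh(x,t)$. The claim follows.

*Step 3.* By Step 1, $P(z)/P(1)\ge2^{-N}z^{h_\psi(x,t)}$ for every $z>0$. Compare this with Step 2, and let $z\to\infty$ and $z\to0$ after $N\to\infty$. ∎

## 4. Asymptotics for flat waves

This section is deterministic. Put $Q_r=[-r,r]^2$ and, for $w\in\mathbb H$,
$$\ell_w(x,t)=x\arg w+t\,\Im w,\qquad\omega(r,w)=\operatorname*{osc}_{Q_r}(\pi h_g-\ell_w).$$
Constants are uniform for $w$ in a compact subset of $\mathbb H$. Vertical sides of rectangles are rounded to threads.

### 4.1. The amplitude of a wave

A *frame* is a family of smooth functions $F_x(t)=e^{\Lambda_x(t)}$ such that $\Im(\Lambda_{x+1}-\Lambda_x)\in(0,\pi)$, and both $F_{x+1}/F_x$ and $\Lambda_x'$ stay in a compact subset of $\mathbb H$. Its *defect* is $\epsilon_x=|F_{x+1}/F_x-\Lambda_x'|$. It is *exact* if the defect vanishes.

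The *amplitude* of a wave $g$ in this frame is the complex function $f_x(t)$ determined by
$$\Im(f_xF_x)=g_x,\qquad\Im(f_xF_{x+1})=g_{x+1}.$$
It does not vanish. Put $b_x=f_{x+1}/f_x-1$, and extend $f$ between threads by $f(x+\tau,t)=f_x(1+\tau b_x)$ for $0\le\tau\le1$.

On this segment $\Im(fF_{x+1})=g_{x+1}$, so $f\ne0$ there when $g_{x+1}\ne0$. When $g_{x+1}=0$, the values of $fF_{x+1}$ at the two ends are
$$g_x/\Im(F_x/F_{x+1})\quad\text{and}\quad g_{x+2}/\Im(F_{x+2}/F_{x+1}).$$
They have the same sign because $g$ is a wave. Therefore $\log f$ is well defined on the whole rectangle. Let $\theta$ be its imaginary part and $J$ its Jacobian.

Following the argument of $f_xF_x$ from one thread to the next shows that, up to a constant,
$$0\le\theta(x,t)+\Im\Lambda_x(t)-\pi h_g(x,t)\le\pi\qquad(x\in\mathbb Z).\tag{16}$$
Between two threads, $\theta$ is monotone in $\tau$ and varies by less than $\pi$.

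**Lemma 13.** *At $(x+\tau,t)$, with $b=b_x(t)$,*
$$J=\frac{(1-\tau)|b|^2\,\Im\Lambda_{x+1}'+E}{|1+\tau b|^2},\qquad|E|\le\epsilon_{x+1}|b|\,|1+b|.\tag{17}$$
*If the defect is small enough, the negative part of $J$ satisfies $\int_0^1J_-\,d\tau\le C\epsilon_{x+1}^2$. If the frame is exact, $\theta$ attains its extrema over any rectangle on the boundary.*

*Proof.* The number $d=F_{x+1}\partial_\tau f$ is real. Differentiating $\Im(fF_{x+1})=g_{x+1}$ in $t$ gives
$$\Im(F_{x+1}\partial_tf)=(1-\tau)\,d\,\Im\Lambda'_{x+1}+\Im\big(f_{x+1}(F_{x+2}-F'_{x+1})\big).$$
Multiplying by $d/|fF_{x+1}|^2$ yields (17).

If $J<0$, then $(1-\tau)|b|\le C\epsilon_{x+1}|1+b|$. On this interval of values of $\tau$ we have $|1+\tau b|\ge|1+b|/2$, so $J\ge-4\epsilon_{x+1}|b|/|1+b|$. The bound on $J_-$ follows.

Suppose that $\theta\le c$ on the boundary of a rectangle. Stokes' theorem for the form $(\theta-c)_+\,d\log|f|$ gives
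$$\iint_{\{\theta>c\}}J=0.\tag{18}$$
For an exact frame $J\ge0$, so $b=0$ on $\{\theta>c\}$. Differentiating the equations defining $f_x$ shows that $f_x'=0$ where $b_x=0$. Hence $\theta$ is locally constant on $\{\theta>c\}$, and this set must be empty. Minima are treated in the same way. ∎

In the *plane frame* $F_x=w^xe^{wt}$, the same differentiation gives $f_x'=w(f_{x+1}-f_x)$. For this frame define
$$e(b)=\int_0^1\frac{(1-\tau)|b|^2}{|1+\tau b|^2}\,d\tau,\qquad\mathcal E(R)=\sum_{|x|\le R}\int_{-R}^Re(b_x)\,dt.$$
We have $e(b)\ge\frac19\min(|b|^2,|b|)$; for $|b|\ge1$, restrict the integral to $\tau\le1/(2|b|)$. Taylor's formula gives $|b-\log(1+b)|\le e(b)$. Thus $\Phi_x=\log f_x$ satisfies
$$|\Phi_x'|+|\Phi_{x+1}-\Phi_x|\le C\big(\sqrt{e(b_x)}+e(b_x)\big),\qquad|\Phi_x'-w(\Phi_{x+1}-\Phi_x)|\le Ce(b_x).\tag{19}$$

**Lemma 14** (Energy estimate). *There are $c,C>0$ such that, if $100\le R\le r/2$ and $\max(1,\omega(r,w))\le\Theta\le cR\log(r/R)$, then*
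$$\mathcal E(R)\le C\Theta^2/\log(r/R).$$

*Proof.* Choose a smooth $\phi$ equal to $0$ on $Q_{R+3}$ and to $20\Theta$ outside $Q_{r-3}$, with
$$|\nabla\phi(p)|\le\frac{C\Theta}{|p|\log(r/R)}.$$
Use the frame $w^xe^{wt+i\phi}$. Its defect obeys a bound of the same form, so it is small.

By (16), the values of $\theta$ on $Q_{R+1}$ exceed all its values on $\partial Q_r$. On $Q_{R+1}$ the frame is the plane frame. Hence (18) and Lemma 13 give
$$\Im w\cdot\mathcal E(R)\le\iint J_-\le C\sum_x\int\epsilon_x^2\,dt\le\frac{C\Theta^2}{\log(r/R)}.\qquad∎$$

### 4.2. Improvement of flatness

**Lemma 15.** *There are $\kappa\in(0,\frac18)$ and $\varepsilon_1,\Theta_1,C>0$ with the following property. If $\omega(r,w)\le\Theta$ and $\Theta_1\le\Theta\le\varepsilon_1r$, then some $w'$ with $|w'-w|\le C\Theta/r$ satisfies $\omega(\kappa r,w')\le\kappa\Theta/2$.*

*Proof.* Consider a sequence of waves with $\Theta\to\infty$, $\Theta/r\to0$ and $w$ convergent. Work in the plane frame, where $\mathcal E(r/2)\le C\Theta^2$. We claim that a subsequence of $(\theta(r\,\cdot)-\theta(0))/\Theta$ converges uniformly on $Q_{1/4}$ to a function harmonic in the coordinate $x+wt$.

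Fix a small $\delta$ and a point of $Q_{r/4}$. Among the dyadic square annuli around it with radii $\varrho\in[\delta r,\sqrt\delta\,r]$, one has energy $E\le C\Theta^2/|\log\delta|$. By (19), Cauchy–Schwarz and averaging, it contains a rectangular loop around the point on which $\theta$ varies by at most
$$C(\sqrt E+E/\varrho)\le C\Theta|\log\delta|^{-1/2}+o(\Theta).$$
By Lemma 13, the oscillation inside the loop obeys the same bound. This gives asymptotic equicontinuity.

By (19), the functions $\Phi_{\lfloor rx\rfloor}(rt)/\Theta$ have bounded total variation on $Q_{1/3}$. After subtracting constants, they converge in $L^1$ along a subsequence. The rescaled error in the second part of (19) has $L^1$ norm $O(\Theta/r)$. So the limit is annihilated by $\partial_t-w\partial_x$, which proves the claim.

By (16), the harmonic limit has oscillation at most $1$. It therefore has bounded gradient at $0$, and lies within $C\kappa^2$ of its tangent plane on $Q_\kappa$. Fix $\kappa$ with $2C\kappa^2<\kappa/4$. Since $w\mapsto\nabla\ell_w$ is a diffeomorphism from $\mathbb H$ onto $(0,\pi)\times(0,\infty)$, the tangent plane can be absorbed by changing $w$ by $O(\Theta/r)$. Thus no sequence of counterexamples exists. ∎

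### 4.3. Scaling limits of waves

A continuous function $H$ on an open rectangle, possibly unbounded, is a *wave limit* if on each compact subrectangle it is a uniform limit of $r_k^{-1}h_{g^k}(r_k\,\cdot)$, up to constants. Here the $g^k$ are waves and $r_k\to\infty$. This class is stable under translations, under the rescalings $H\mapsto d^{-1}H(d\,\cdot)$, and under locally uniform limits.

Put $\mathcal Q_w=\partial_t^2-2\Re w\,\partial_x\partial_t+|w|^2\partial_x^2$.

**Lemma 16.** *Let $H$ be a wave limit, and let $\phi$ be smooth with $\nabla\phi(p)=\nabla\ell_w$. If $\pi H-\phi$ has a local maximum at $p$, then $\mathcal Q_w\phi(p)\ge0$. At a local minimum, $\mathcal Q_w\phi(p)\le0$.*

*Proof.* Take $p=0$ and $\beta\in\mathbb C\setminus\{0\}$. The power function $F_0=(\beta r+t)^{\beta wr}$, together with the power functions that are its derivatives and primitives, gives an exact frame on $Q_{\delta r}$ for small $\delta$. Indeed
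$$F_{x+1}/F_x=\frac{\beta wr-x}{\beta r+t}.$$
Up to constants, $r^{-1}\Im\Lambda(r\,\cdot)$ converges to a smooth function $\phi_\beta$. At $0$ it has gradient $\nabla\ell_w$, and its second derivatives $(xx,xt,tt)$ are $-\Im\big(\beta^{-1}(w^{-1},1,w)\big)$. Together with the plane frame, this realizes every Hessian annihilated by $\mathcal Q_w$.

Suppose $\mathcal Q_w\phi(0)<0$ at a local maximum. Choose $\phi_\beta$ with Hessian $D^2\phi(0)+c\,\mathrm{Id}$, where $c>0$. Then $\pi H-\phi_\beta$ has a strict local maximum. For large $r_k$, this contradicts (16) and Lemma 13. The other case is symmetric. ∎

**Proposition 17.** *There are $\varepsilon_0,\alpha,C>0$ such that the following holds. Let $H$ be a wave limit inside $Q_d$, with $\operatorname{osc}_{Q_d}(\pi H-\ell_{w_0})\le\varepsilon_0d$.*

1. *In the interior of $Q_{d/2}$, $H$ is smooth, and (3) defines a function $w$ with values in $\mathbb H$ satisfying (4). For $q$ in this square and $\varrho\le d/4$,*
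$$\operatorname*{osc}_{q+Q_\varrho}(\pi H-\ell_{w(q)})\le C\varrho\,(\varrho/d)^\alpha.\tag{20}$$
2. *Let $g^k$ be any waves approximating $H$ near $q$, and let $(x_k,t_k)/r_k\to q$ with $x_k\in\mathbb Z$. There are $c_k\neq0$ such that, locally uniformly in $(x,t)$,*
$$g^k_{x_k+x}(t_k+t)=\Im\big(c_k\,w(q)^xe^{w(q)t}\big)+o(|c_k|).$$

*Proof.* Suppose $\omega(r,w_0)\le\varepsilon r$ with $\varepsilon$ small. Iterating Lemma 15 produces slopes $w_i$ with
$$|w_{i+1}-w_i|\le C2^{-i}\varepsilon,\qquad\omega(\kappa^ir,w_i)\le(\kappa/2)^i\varepsilon r.$$
The iteration continues until the last bound drops below $\Theta_1$. For fixed $\varepsilon$ and $r\to\infty$, both the number of steps and the final radius tend to infinity.

Apply this around $r_kq$ and let $k\to\infty$. We obtain (20), with $\kappa^\alpha=\frac12$, so $H$ is $C^{1,\alpha}$. By Lemma 16, it is a viscosity solution of $\mathcal Q_{w(\cdot)}H=0$, viewed as a linear equation with Hölder coefficients. Schauder theory makes it smooth.

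By (3), the identities $H_{xt}=H_{tx}$ and $\mathcal Q_wH=0$ say that $(w_t-ww_x)/w$ and $w_t-ww_x$ are both real. This gives (4).

For the second part, start the iteration around $(x_k,t_k)$, with slope $w(q)$ and radius $\varrho r_k$. By (20), $\varepsilon$ is as small as we wish when $\varrho$ is small. We end with a slope $w'$ within $C\varepsilon$ of $w(q)$, and with $\omega(r',w')\le\Theta_1$ where $r'\to\infty$.

Lemma 14 then gives $\mathcal E(R)\to0$ for every fixed $R$, in the plane frame of $w'$. By (19), $\log f$ is asymptotically constant on $Q_R$. Letting $\varepsilon\to0$ slowly completes the proof. ∎

## 5. The limiting height function and the continuity of the density

Let $v=\Re w$. Equation (4) reads $j_t=(vj)_x$ and $v_t=vv_x-\pi^2jj_x$. Substituting in (5) gives, for smooth $u(x,t)$ and $\chi(t)$,
$$j\,\mathcal Lu=u_{tt}-\partial_x\big(2v\,u_t-|w|^2u_x\big),\qquad\mathcal L(j\chi)=\chi''.\tag{21}$$

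*Proof of Theorem 2.* Let $I$ be an open interval on which $H(\cdot,1)>H(\cdot,0)$. For large $N$, the threads over a compact part of $I$ belong to a single connected piece. Apply Lemma 11 and Proposition 12 to $g_x(t)=N^{-x}\psi_x(t/N)$. They show that $H$ is a wave limit on $I\times(0,1)$.

At a point of $L$, differentiability gives the hypothesis of Proposition 17 for small $d$. So $L$ is open, and $H$ is smooth there and satisfies (4).

It remains to exclude a point $p\in\mathbb R\times(0,1)$ outside $L$ with $j_*:=\limsup_{q\to p}j(q)>0$.

*Step 1: blow-up.* Choose $p_k\in L$ tending to $p$ with $j(p_k)\to j_*$. By (2), we may assume $w(p_k)\to w_*\in\mathbb H$. Fix $0<\varepsilon<\min(\varepsilon_0,\Im w_*)$ and consider
$$d\longmapsto d^{-1}\operatorname*{osc}_{p_k+Q_d}\big(\pi H-\ell_{w(p_k)}\big).$$
Whenever this is at most $\varepsilon$, $H$ is nonconstant on each vertical section of the square, so Proposition 17 applies. The function tends to $0$ as $d\to0$. It exceeds $\varepsilon$ at $d=4|p_k-p|$, since $p\notin L$. Hence it equals $\varepsilon$ at some $d_k\to0$.

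Along a subsequence, $d_k^{-1}(H(p_k+d_k\,\cdot)-H(p_k))$ converges to a Lipschitz function $H^*$, which is a wave limit on $(-1,1)\times\mathbb R$. Put $u=\pi H^*-\ell_{w_*}$. Then $\operatorname{osc}_{Q_1}u=\varepsilon$. Moreover $u$ is non-increasing in $t$, because $H_t=j$ almost everywhere. We shall reach a contradiction by showing that $u=0$ on $Q_1$.

*Step 2: $u$ vanishes on a vertical strip.* By Proposition 17, $H^*$ is smooth near $0$. By (20) at the points $p_k$, its complex slope at $0$ is $w_*$. So its density has a maximum at $0$, and is locally constant by (21) and the strong maximum principle. Equation (4) then makes the complex slope locally constant. Thus $u=0$ on some $Q_\varrho$.

On the half-strips $\{|x|<\varrho,\ \pm t>0\}$, the function $u$ has a constant sign and has interior zeros. Hopf's barrier argument applies through Lemma 16, since the barriers can be taken with arbitrarily small gradient. Therefore $u=0$ for $|x|<\varrho$. Being Lipschitz, $u$ is then bounded for $|x|\le1$.

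*Step 3: $u$ vanishes for $|x|<1$.* Suppose $u(x_1,t_1)=c>0$ with $0<x_1<1$; the other choices of signs are symmetric. Then $u(x_1,t)\ge c$ for all $t\le t_1$. On $[0,x_1]\times(-\infty,t_1]$, minimize
$$u-\delta e^x+\delta^2(t-t_2)^2,$$
with $\delta$ small and then $t_2$ very negative. This function is at least $-\delta$ on the boundary and is smaller at $(\varrho/2,t_2)$. So the minimum is interior, and there $\delta|t-t_2|=O(1)$.

At that point, $\phi=\ell_{w_*}+\delta e^x-\delta^2(t-t_2)^2$ has gradient $\nabla\ell_w$ with $w=w_*+O(\delta)$. But $\mathcal Q_w\phi=\delta|w|^2e^x-2\delta^2>0$, contradicting Lemma 16. ∎

## 6. Asymptotics for the kernel in the liquid region

### 6.1. The response to one box

Fix a small disc with closure in $L$, and use the connected piece covering it. For a corner $y$ of this piece and $k\in\mathbb Z$, put
$$q_k^y(x,t)=N^{-k}\,\psi^y_{\lfloor Nx\rfloor+k}(t)\,\gamma^y_{\lfloor Nx\rfloor}(t).$$

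Propositions 12 and 17 apply to $\psi^y$. They also apply to $\gamma^y$, through the conjugate shape, whose complex slope is $-\bar w$. Let $(\xi,\eta)\in\mathbb Z\times\mathbb R$ be coordinates at scale $1/N$ around a point $p$ of the disc, and let $w=w(p)$. The two rescaled factors are asymptotically $\Im(cw^\xi e^{w\eta})$ and $\Im(c'w^{-\xi}e^{-w\eta})$. With $\sigma^y(p)=-icc'/2$, we get
$$q_k^y=\Im(\sigma^yw^k)+\tfrac12\Re\big(c\,\overline{c'}\,w^ke^{2i\ell_w(\xi,\eta)}\big)+o(|\sigma^y|)\tag{22}$$
for bounded $k,\xi,\eta$. Since those propositions allow arbitrary sequences of corners and base points, the error is uniform in $y$ and $p$.

A bar will denote mollification at scale $R_N/N$, where $R_N\to\infty$ slowly enough for (22) to hold on windows of that size. Mollification removes the oscillating term.

**Proposition 18.** *The function $\sum_y|\sigma^y|$ is bounded in $L^4$, locally in the disc. For any $\epsilon_y\in[-1,1]$, possibly depending on $N$, every weak limit of*
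$$\Xi_N(x,t)=N^{-1}\sum_y\epsilon_yr_y\Psi^y(Nx,t)$$
*is $\mathcal L$-harmonic in $L$.*

*Proof.* Corners of other pieces do not contribute in the disc. Fix $y$ and put
$$P_k(x,t)=\sum_{i\le Nx}N^{-k}\psi^y_{i+k}(t)\gamma_i^y(t),\qquad k=0,1.$$
By (12), $P_0=r_y\Psi^y(Nx,t)$. The jumps of $P_k$ in $x$ are $q_k^y$. Since $\gamma_i'=-\gamma_{i-1}$, telescoping gives $\partial_tP_k=Nq^y_{k+1}$. Therefore
$$\nabla\bar P_k=N\big(\Im(\sigma^yw^k),\,\Im(\sigma^yw^{k+1})\big)+o(N|\sigma^y|).\tag{23}$$
In particular $|\nabla\bar P_0|$ is comparable to $N|\sigma^y|$.

Since $w^2=2w\Re w-|w|^2$, (23) gives
$$\nabla\bar P_1=\big(\partial_t\bar P_0,\ 2\Re w\,\partial_t\bar P_0-|w|^2\partial_x\bar P_0\big)+o(|\nabla\bar P_0|).$$
Taking the curl and using (21), we obtain $j\mathcal L\bar P_0=\operatorname{div}E$, where $|E|=o(|\nabla\bar P_0|)$ uniformly.

So $\bar P_0$ solves a homogeneous divergence-form equation whose coefficients are uniformly close to a fixed smooth elliptic matrix. For such equations, Meyers' estimate [Mey63] and local boundedness control the local $L^4$ norm of the gradient by the $L^1$ norm of the solution. By (7), the latter is at most $r_y/N$. Thus locally
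$$\|\sigma^y\|_4\le Cr_y/N^2,\qquad\|E\|_4=o(r_y/N).$$
Summing over $y$, with $\sum r_y\le N^2$, proves both assertions. ∎

### 6.2. Recovering the bead kernel

*Proof of Theorem 4.* A half-turn of the shape reverses sites and time, transposes $K$, exchanges $U$ and $\widetilde U$, and preserves $w$. So $\widetilde U$ is also a sum of products $\psi\gamma$ satisfying (22) and the $L^4$ bound. Let $\Sigma$ be the sum of the $|\sigma|$ over both families.

Put $\kappa_k(x,t)=N^{-k}K_t(\lfloor Nx\rfloor+k,\lfloor Nx\rfloor)$, and define $u_k,\tilde u_k$ in the same way from $U,\widetilde U$. Then (13) reads
$$k\kappa_k=-tu_k-(1-t)\tilde u_k,\qquad\partial_t\kappa_k=u_k-\tilde u_k=N\big(\kappa_{k+1}(x,t)-\kappa_{k+1}(x-\tfrac1N,t)\big).\tag{24}$$
By (22), $|u_k|+|\tilde u_k|\le C_k\Sigma$. Also $0\le\kappa_0\le1$. So each $\kappa_k$, interpolated linearly in $x$, is locally bounded in $W^{1,4}$, hence precompact for local uniform convergence.

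Along a subsequence, (22) and (24) give $k\kappa_k\to\Im(\beta w^k)$ for all $k\in\mathbb Z$, with a single function $\beta\in L^4_{\rm loc}$. The case $k=0$ shows that $\beta$ is real. On the other hand, $\kappa_0\to H_x$ and $\kappa_1\to H_t$ weakly by (1), so $\beta=1/\pi$. Therefore, locally uniformly,
$$\kappa_k\longrightarrow\frac1{2\pi i}\int_{\bar w}^w\zeta^{k-1}\,d\zeta\qquad(k\in\mathbb Z),$$
with the path to the right of $0$.

We next check that one may take $C_k=C^{k+1}$ for $k\ge0$. Let $g$ be one of the rescaled factors $\psi$, centered at a point of a smaller disc and normalized by $|g_0(0)|+|g_1(0)|=1$. Proposition 17 gives $|g_{x+2}|\le C(|g_x|+|g_{x+1}|)$ on some $Q_{\delta N}$. Hence $|g_k(0)|\le C^k$ for $k\le\delta N$.

By Gronwall's lemma, $|g_0|\le C^N$ on $[-\delta N,\delta N]$. As $g_0$ has degree at most $N$, such a bound also holds on the complex disc of radius $N$. Cauchy's inequality now covers $\delta N\le k\le N$, and $g_k=0$ for larger $k$.

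By (24) and Morrey's inequality, $|\kappa_k|\le C^{k+1}$ near $p$ for $k\ge0$. After rescaling time and conjugating by $N^{y-x}$, the kernel (11) becomes
$$\sum_{l\ge0}\frac{(t-s)^l}{l!}\Big(\kappa_{x-y+1+l}-\mathbf 1_{t>s}\mathbf 1_{x-y+1+l=0}\Big),$$
where the $\kappa$'s are evaluated at points tending to $p$. By dominated convergence, this tends locally uniformly to (6). The indicator term is the residue that moves the path to the left of $0$. Locally uniform convergence of kernels implies convergence of the processes [BBFM23, Section 2.2]. ∎

## 7. Convergence to the Gaussian free field

### 7.1. Green operators

For $s\in[0,1)$, let $L_s=L\cap\{t>s\}$. The function $\frac12j\,(t-s)(1-t)$ has $\mathcal L$-image $-1$ by (21). It tends to $0$ on $\partial L_s$ by Theorem 2 and (2).

Use it as a barrier on an exhaustion of $L_s$ by smooth open sets. We obtain a symmetric operator $G_s$ such that
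$$\mathcal LG_s\varphi=-\varphi,\qquad|G_s\varphi|\le\tfrac12\|\varphi\|_\infty\,j\,(t-s)(1-t).\tag{25}$$
The maximum principle gives uniqueness, and $G=G_0$.

Fix a smooth $\varphi$, and define
$$D(x,s)=\frac{(\partial_tG_s\varphi)(x,s)}{j(x,s)}\quad\text{on }L,\qquad D=0\quad\text{elsewhere}.$$
By (25), $D$ is bounded. By the maximum principle, $G_s\varphi$ depends continuously on $s$ in the uniform norm. Boundary regularity on the flat part of $\partial L_s$ then shows that $D$ is continuous on $L$.

**Lemma 19.** *Let $0<s<1$. If $\Xi$ is continuous on $L\cap\{t\ge s\}$, $\mathcal L$-harmonic in $L_s$, and bounded by $Cj\,(1-t)$, then*
$$\iint_{L_s}\varphi\,\Xi=\int\Xi(x,s)D(x,s)\,dx.\tag{26}$$
*Moreover,*
$$\iint_L\varphi\,G\varphi=\iint j\,D^2.\tag{27}$$

*Proof.* For $\chi\in C_c^\infty(L)$, the function $\chi+G_s\mathcal L\chi$ is harmonic, with boundary values $\chi$. Symmetry of $G_s$ and Green's formula give (26) for this function. In general, $\Xi$ tends to $0$ on $\partial L$, so its boundary values are uniform limits of such $\chi$. The maximum principle gives (26).

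Put $V(s)=\iint_{L_s}\varphi\,G_s\varphi$. For $s'>s$, apply (26) on $L_{s'}$ to $G_s\varphi-G_{s'}\varphi$. Together with (25), this gives
$$V(s)-V(s')=\int G_s\varphi(x,s')\,D(x,s')\,dx+O\big((s'-s)^2\big).$$
So $V$ is Lipschitz, and dominated convergence gives $V'(s)=-\int jD^2\,dx$. Since $V(s)\to0$ as $s\to1$, (27) follows. ∎

### 7.2. The bracket of the martingale

**Proposition 20.** *For every $s\in(0,1)$, in probability,*
$$\sum_yr_y(s)D_y(s)^2\longrightarrow\int j(x,s)D(x,s)^2\,dx.$$

*Proof.* By (10), every subsequence has a further subsequence along which, almost surely, $N^{-1}\mathbb E[h(Nx,t)\mid\mathcal F_s]\to H(x,t)$ for all $t\ge s$. Fix such a realization. The shapes $\lambda/\nu(s)$ then satisfy (1) after an affine change of time, so all the preceding results apply to them.

For arbitrary $\epsilon_y\in[-1,1]$, put
$$\Xi_N=N^{-1}\sum_y\epsilon_yr_y(s)\Psi^y_s(Nx,t),\qquad m_N=N^{-2}\sum_y\epsilon_yr_y(s)\,\delta_{y/N}.$$
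By (7), $\int|\Xi_N|\,dx$ and the total variation of $m_N$ are bounded. Let $\Xi$ and $m_\infty$ be subsequential weak limits. Positivity of the responses and (14) give
$$|\Xi|\le j\,\frac{1-t}{1-s}.$$
By Proposition 18, $\Xi$ is harmonic in $L_s$.

By Lemma 8, $\int(\lfloor Nx\rfloor/N)^k\,\Xi_N\,dx$ is a bounded sequence of polynomials in $t$ of bounded degree. Its value at $t=s$ is $\int x^k\,dm_N$. Passing to the limit shows that $\Xi(x,t)\,dx\to m_\infty$ weakly as $t\downarrow s$. In particular $|m_\infty|\le j(x,s)\,dx$, with equality when all $\epsilon_y=1$.

The measure $j(x,s)\,dx$ is carried by points of $L$, where $D$ is continuous. So we may apply (26) at $s'$ and let $s'\downarrow s$, obtaining $\iint\varphi\,\Xi=\int D(x,s)\,dm_\infty$. By the definition (9) of $D_y(s)$, this says that
$$N^{-2}\sum_y\epsilon_yr_y(s)\big(ND_y(s)-D(y/N,s)\big)\longrightarrow0.$$
Choose $\epsilon_y$ to be the sign of the bracket. Both $ND_y(s)$ and $D$ are bounded, so we may replace $ND_y(s)$ by $D(y/N,s)$ in $\sum_yr_y(s)D_y(s)^2$. The result follows from $N^{-2}\sum_yr_y(s)\delta_{y/N}\to j(x,s)\,dx$. ∎

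*Proof of Theorem 3.* The random variable in the theorem is $\mathsf M_1-\mathsf M_0$. The jumps of $\mathsf M$ are $O(1/N)$, and its bracket has bounded density. By Proposition 20, for every $s$,
$$\langle\mathsf M\rangle_s\longrightarrow\int_0^s\!\!\int jD^2\,dx\,dt\quad\text{in probability}.$$
A martingale with uniformly vanishing jumps and a deterministic continuous limiting bracket converges to the corresponding Gaussian martingale [JS03, Chapter VIII]. The variance at time $1$ is given by (27). Bernstein's inequality from Section 2.1 gives convergence of moments. ∎

## 8. Limits for standard Young tableaux

*Proof of Corollary 5.* Write $T=\tau_{\mathsf T}$, where $\tau_1<\dots<\tau_n$ are uniform order statistics independent of $\mathsf T$. The process $B_N(t)=N(\tau_{\lceil nt\rceil}-t)$ converges to $m^{-1/2}$ times a Brownian bridge, and its supremum has bounded moments. By (10), the bead measure of $\mathsf T/n$, with threads rescaled by $1/N$ and mass by $N^{-2}$, converges in probability to $j\,dx\,dt$.

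A first-order expansion in the entries shows that the linear statistics of $T$ and of $\mathsf T/n$ differ by
$$-\int_0^1\bar\varphi(t)B_N(t)\,dt+o(1)\qquad\text{in }L^1.$$
This integral is independent of $\mathsf T$ and asymptotically Gaussian. Dividing characteristic functions gives the stated variance.

Locally, the beads of $T$ are those of $\mathsf T/n$ shifted by $B_N(t_N)$, up to displacements $o(1)$. So the local processes of $\mathsf T/n$ are tight. Any limit $\mathcal P$, shifted by an independent nondegenerate Gaussian variable, has the law of $M_{w(p)}$, which is translation invariant.

For a bounded continuous functional $\Phi$, the bounded continuous function $u\mapsto\mathbb E\,\Phi(\mathcal P+u)$ therefore has a constant Gaussian convolution. Since the Fourier transform of a Gaussian does not vanish, the function is itself that constant. Hence $\mathcal P$ has the law of $M_{w(p)}$. ∎
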